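# Wave front sets and the orbit method up to a bounded error

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction

I. A metric on the dual of a Lie algebra
- I.1. The bracket estimate
- I.2. Comparison of the norms
- I.3. The coadjoint action

II. Decomposition into localized vectors
- II.1. Localizing operators
- II.2. Two orthogonality estimates
- II.3. The decomposition

III. The coarse spectrum of a unitary representation
- III.1. Lifting approximate eigenvalues
- III.2. Descent to a subalgebra
- III.3. Restrictions and tensor products
- III.4. The wave front set

IV. Comparison with coadjoint orbits
- IV.1. Induced and square-integrable representations
- IV.2. Solvable groups
- IV.3. Tempered representations

References

**Abstract:** To every unitary representation of a real Lie group $G$ we attach a subset of $\mathfrak g^*$ whose asymptotic cone is Howe's wave front set. It obeys Kirillov's rules for restrictions and tensor products, with an error bounded independently of the representation. For a solvable group, of type I or not, it lies at bounded distance from the coadjoint orbits of the representation. This determines the wave front set of every unitary representation of such a group. For an irreducible tempered representation of a reductive group, we deduce that the wave front set of any restriction is the closure of the projected wave front set.

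**Mathematics Subject Classification:** 22E30, 22E27, 22E46, 35A18.

## Introduction

The orbit method predicts that a unitary representation $\pi$ of a Lie group $G$ has a spectrum in $\mathfrak g^*$, that restriction to a subgroup projects this spectrum, and that a tensor product adds the spectra [Ki]. These rules are exact for simply connected nilpotent groups, and hold asymptotically for compact groups [He].

For an arbitrary group one has the wave front set $WF(\pi)$ of R. Howe [Hw2], a closed cone in $\mathfrak g^*$ which is expected to be the asymptotic cone of the orbits. D. Manchon [M2] described it by symbols on $\mathfrak g^*$, extended it to distribution vectors, and applied it to restrictions. It also underlies the criteria for discrete decomposability in [Ko] and [Kt].

A cone does not retain enough information to obey the rules. A generic orbit of the oscillator group is a paraboloid, whose asymptotic cone projects to $0$ in the dual of the Heisenberg algebra. The restricted representation nevertheless has a plane as its wave front set. The symbol classes $S^m_\rho$, $\rho>\frac12$, of [M1] and [M2] locate a point $\xi$ only to within $|\xi|^\rho$. This is also insufficient, because a very large $\xi$ can have a small projection.

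We show that the rules hold for every Lie group and every unitary representation, with a *bounded* error. Take a Euclidean norm on $\mathfrak g$, multiplied by a large constant. For $\xi\in\mathfrak g^*$ define a skew-symmetric operator $B_\xi$ and a new norm by
$$\langle B_\xi X,Y\rangle=\xi([X,Y]),\qquad |X|_\xi^2=\langle(1-B_\xi^2)^{1/2}X,X\rangle. \tag{$*$}$$
If $(X_j)$ is an orthonormal basis for $|\cdot|_\xi$, put
$$d_\pi(\xi)^2=\inf_{v\in\mathcal H_\pi^\infty,\ \|v\|=1}\ \sum_j\big\|\big(d\pi(X_j)-i\xi(X_j)\big)v\big\|^2. \tag{$**$}$$
The *coarse spectrum* of $\pi$ is $\Sigma(\pi)=\{\xi: d_\pi(\xi)<r_0\}$, where $r_0$ is a large constant depending only on the dimension. We write $S\approx S'$ when the Hausdorff distance between two sets is bounded independently of the representations involved. We write $AC(S)$ for the asymptotic cone of $S$.

**Theorem III.3.1.** *Let $G$ be any Lie group.*

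1. *Up to $\approx$, the set $\Sigma(\pi)$ does not depend on the choices made. For $G=\mathbb R^m$ it is the $r_0$-neighbourhood of the support of the spectral measure.*
2. *For every homomorphism of Lie groups $\varphi:H\to G$, we have $\Sigma(\pi\circ\varphi)\approx\varphi^*\Sigma(\pi)$.*
3. *We have $\Sigma(\pi_1\otimes\pi_2)\approx\Sigma(\pi_1)+\Sigma(\pi_2)$.*
4. *If $\pi$ is weakly equivalent to a family $(\pi_s)$, then $\Sigma(\pi)=\bigcup_s\Sigma(\pi_s)$.*

**Theorem III.4.1.** *We have $WF(\pi)=AC(\Sigma(\pi))$.*

No hypothesis of properness, admissibility or type I is made. We then compare $\Sigma(\pi)$ with coadjoint orbits. For a connected, simply connected solvable group, let $\Omega(\pi)$ be the union of the orbits of those Auslander–Kostant–Pukanszky representations which are weakly contained in $\pi$.

**Theorem IV.2.1.** *For every unitary representation of such a group, $\Sigma(\pi)\approx\Omega(\pi)$. Consequently $WF(\pi)=AC(\Omega(\pi))$, and $WF(\pi\circ\varphi)=AC(\varphi^*\Omega(\pi))$ for every homomorphism $\varphi:H\to G$.*

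**Theorem IV.3.1.** *Let $\pi,\pi'$ be irreducible tempered representations of a connected linear reductive group $G$. Then $\Sigma(\pi)$ is contained in the sum of $WF(\pi)$ and a ball. For every homomorphism $\varphi:H\to G$,*
$$WF(\pi\circ\varphi)=\overline{\varphi^*WF(\pi)},\qquad WF(\pi\otimes\pi')=\overline{WF(\pi)+WF(\pi')}.$$

The equality of the wave front set with the asymptotic cone of the orbits was known for compact groups [KV], [Hw2], for tempered representations of reductive groups [R], [HHO], and for nilpotent groups [BW]. For restrictions, the inclusion $\varphi^*WF(\pi)\subset WF(\pi\circ\varphi)$ is due to Howe [Hw2]. Induced representations are treated in [HHO] and [HW]. We do not identify $\Sigma(\pi)$ for non-tempered representations of reductive groups, and for tempered ones we prove only the inclusion stated.

Our model is Howe's Kirillov theory for compact $p$-adic groups [Hw1]: the unit ball of $|\cdot|_\xi$ plays the part of a polarizing lattice at $\xi$. Localized vectors are central in the work of P. Nelson and A. Venkatesh [NV]. Nelson [N] introduced symbols which are thin transversally to the orbits, near regular points of a reductive Lie algebra, and P. Głowacki [Gl] used a Hörmander metric for homogeneous groups. The point of $(*)$ is that it works at every point of the dual of every Lie algebra. The partition and almost orthogonality arguments of Part II follow the pattern of [Hr] and [BC].

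**Notations:**

(0.1) Lie groups are real, second countable, and of dimension at most $n$. Except in §§ III.4 and IV.3, the letters $C,c$ denote positive constants depending only on $n$ and on their subscripts. We write $gX$ and $g\xi$ for the adjoint and coadjoint actions.

(0.2) The Euclidean norm on $\mathfrak g$ satisfies $|[X,Y]|\le\varepsilon|X||Y|$ with $\varepsilon\le 1/(16n)$. Any norm does so after multiplication by a large constant. The value of $\varepsilon$ is fixed in § III.3, and earlier constants do not depend on it. We identify $\mathfrak g^*$ with $\mathfrak g$ by this norm, put $A_\xi=(1-B_\xi^2)^{1/2}$, and write $|\zeta|_\xi^*=|A_\xi^{-1/2}\zeta|$ for the norm dual to $|\cdot|_\xi$.

(0.3) Representations are unitary and nonzero, and vectors are smooth. We put $\widehat X=-i\,d\pi(X)$ and $X_\xi=\widehat X-\xi(X)$. These operators are symmetric. We use two results of [Po]: a dense invariant space of smooth vectors is dense in the smooth topology, and the smooth vectors of an induced representation are smooth sections.

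(0.4) A point $\xi_0\ne0$ lies outside $WF(\pi)$ if, for some $\psi\in C_c^\infty(\mathfrak g)$ with $\psi(0)\neq0$, the norm of
$$\int\psi(X)e^{-i\xi(X)}\pi(\exp X)\,dX$$
decreases rapidly for $\xi$ in a conic neighbourhood of $\xi_0$. Up to the sign convention this is Howe's definition ([Hw2, Th. 1.4], [M2, § II.4]). We include $0$ in $WF(\pi)$. The cone $AC(S)$ is the set of limits of sequences $t_k\xi_k$ with $\xi_k\in S$ and $t_k\to0^+$.

(0.5) We use the Hahn–Banach theorem in the following form. Let $\Phi:F\to F'$ be a linear map between normed spaces, and suppose $|\eta(Y)|\le|Y|+|\Phi Y|$ for all $Y\in F$. Then $\eta=\eta_1+\Phi^*\zeta$ with $\eta_1,\zeta$ of norm at most $1$.

We also use Heinz's inequality. If $A,A'$ are positive, $\|T\|\le c$ and $|A'Tx|\le c|Ax|$ for all $x$, then $|A'^{1/2}Tx|\le c|A^{1/2}x|$ for all $x$.

## I. A metric on the dual of a Lie algebra

### I.1. The bracket estimate

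The spectral theorem gives
$$|X|\le|X|_\xi\le(1+|\xi|)^{1/2}|X|,\qquad|\xi([X,Y])|\le|X|_\xi|Y|_\xi, \tag{1}$$
$$|X|_\xi^2-|X|^2\le(|B_\xi X|_\xi^*)^2\le|X|_\xi^2. \tag{2}$$

**Lemma I.1.1.** *Put $\kappa=2n\varepsilon\le\frac18$. For every $\xi$,*
$$|[X,Y]|_\xi\le\kappa\big(|X|_\xi|Y|+|X||Y|_\xi\big).$$

*Proof.* Since $B_\xi X=-\operatorname{ad}^*(X)\xi$, the Jacobi identity reads
$$B_\xi[X,Y]=\operatorname{ad}^*(X)B_\xi Y-\operatorname{ad}^*(Y)B_\xi X.$$
Let $(e_i)$ be an orthonormal eigenbasis of $A_\xi$, with eigenvalues $a_i\ge1$. Then $|A_\xi[e_i,e_j]|\le\varepsilon(1+a_i+a_j)$, and therefore
$$|[e_i,e_j]|_\xi^2\le|[e_i,e_j]|\,|A_\xi[e_i,e_j]|\le2\varepsilon^2(a_i+a_j).$$
Expand $X$ and $Y$ in this basis and apply the Cauchy–Schwarz inequality. •

By induction, an iterated bracket of $X_0,\dots,X_k$ has $\xi$-norm at most $\kappa^k\sum_i|X_i|_\xi\prod_{j\ne i}|X_j|$. Let $f$ be a power series with coefficients bounded by $1$, and put $V(X)=f(\operatorname{ad}X)Y$. Summing the series gives, for $|X|\le2$,
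$$|V(X)|_\xi\le C(|Y|_\xi+|X|_\xi|Y|),\qquad|d^lV(X)|_\xi\le C_l(1+|X|_\xi)|Y|_\xi. \tag{3}$$
Here and below, $|d^l\cdot|_\xi$ is the norm of the $l$-th differential relative to $|\cdot|_\xi$. The estimates apply in particular to $\beta(z)=z/(e^z-1)$.

### I.2. Comparison of the norms

**Lemma I.2.1.**

1. *The norms $|\cdot|_\xi$ and $|\cdot|_{\xi+\zeta}$ differ by a factor of at most $C(1+|\zeta|_\xi^*)$.*
2. *If $|(\eta-\xi)(Y)|\le\delta(|Y|_\xi+|Y|_\eta)$ for all $Y$, then $|\eta-\xi|_\xi^*\le C(1+\delta)^3$.*

*Proof.* For $s\ge1$ and $0\le t\le 1$ put $P_t=(s^4-B_{\xi+t\zeta}^2)^{1/2}$. Then
$$A_{\xi+t\zeta}\le P_t\le s^2A_{\xi+t\zeta},\qquad P_t\ge s^2.$$
By Lemma I.1.1, the operator $P_0^{-1/2}B_\zeta P_0^{-1/2}$ has norm at most $2\kappa|\zeta|_\xi^*/s$. Take $s=C(1+|\zeta|^*_\xi)$, so that its Hilbert–Schmidt norm is at most $\frac14$.

Diagonalize $iB_{\xi+t\zeta}$, with eigenvalues $b_j$, and put $p_j=(s^4+b_j^2)^{1/2}$. Differentiating $P_t^2$ gives
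$$(\dot P_t)_{jk}=\frac{b_j+b_k}{p_j+p_k}\,(iB_\zeta)_{jk}.$$
The fraction has modulus at most $1$. Hence
$$\|P_t^{-1/2}\dot P_tP_t^{-1/2}\|_{HS}\le\|P_t^{-1/2}B_\zeta P_t^{-1/2}\|_{HS}.$$
As long as $P_t\ge\frac12P_0$, the right side is at most $\frac12$. By continuity, $e^{-1/2}P_0\le P_t\le e^{1/2}P_0$ on all of $[0,1]$. This proves 1).

For 2), write $\eta-\xi=\zeta_1+\zeta_2$ with $|\zeta_1|_\xi^*\le\delta$ and $|\zeta_2|_\eta^*\le\delta$. Compare the norms at $\xi$ and at $\eta$ with the norm at $\xi+\zeta_1=\eta-\zeta_2$. By 1) they differ by a factor of at most $C(1+\delta)^2$. •

### I.3. The coadjoint action

Let $G_1$ be the set of endpoints of paths of length at most $1$ issuing from the identity, for the left-invariant metric. For $g\in G_1$ we have $\|\operatorname{Ad}g^{\pm1}\|\le2$.

**Lemma I.3.1.** *For $g\in G_1$ we have $\frac12|X|_\xi\le|gX|_{g\xi}\le2|X|_\xi$.*

*Proof.* We have $|A_\xi X|^2=|X|^2+|\operatorname{ad}^*(X)\xi|^2$, so $|A_{g\xi}\,gX|\le2|A_\xi X|$. Apply Heinz's inequality, and do the same for $g^{-1}$. •

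The next lemma says that a ball for $|\cdot|_\xi^*$ has bounded thickness transversally to the orbits.

**Lemma I.3.2.** *If $|\eta-\xi|_\xi^*\le M$, there exists $g\in G_1$ such that $|g\eta-\xi|\le C_M$.*

*Proof.* Let $\gamma(t)=\xi+t(\eta-\xi)$. By Lemma I.2.1 there is $s=C_M\ge1$ with $(|\dot\gamma|_\gamma^*)^2\le s$ on $[0,1]$. Put $Z=(s+B_\gamma)^{-1}\dot\gamma$. Since $s^2-B_\gamma^2\ge sA_\gamma$, we have $|Z|\le1$.

Solve $g^{-1}\dot g=Z$ with $g(0)=e$. Then
$$\frac d{dt}(g\gamma)=\operatorname{Ad}^*(g)(\dot\gamma-B_\gamma Z)=s\operatorname{Ad}^*(g)Z.$$
It follows that $|g(1)\eta-\xi|\le2s$. •

## II. Decomposition into localized vectors

### II.1. Localizing operators

With $(X_j)$ orthonormal for $|\cdot|_\xi$, put
$$\|v\|_{\xi,N}^2=\sum_{k=0}^N\ \sum_{j_1,\dots,j_k}\|(X_{j_1})_\xi\cdots(X_{j_k})_\xi v\|^2.$$
A *window* is a smooth function $\psi$ on $\mathfrak g$ supported in $\{|X|\le1\}$. Let $d_\xi X$ be the Lebesgue measure of $|\cdot|_\xi$, and define
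$$p_{\xi,N}(\psi)=\max_{l\le N}\sup_X(1+|X|_\xi)^N|d^l\psi(X)|_\xi,$$
$$T_\xi(\psi)=\int\psi(X)e^{-i\xi(X)}\pi(\exp X)\,d_\xi X.$$
The operator $T_\xi(\psi)$ has norm at most $Cp_{\xi,n+1}(\psi)$ and takes its values in the smooth vectors. Its adjoint has the window $\overline{\psi(-X)}$.

**Lemma II.1.1.** *If $|Y|_\xi\le1$, then $Y_\xi T_\xi(\psi)$ and $T_\xi(\psi)Y_\xi$ are of the form $T_\xi(\psi')$, with $p_{\xi,N}(\psi')\le C_N\,p_{\xi,N+2}(\psi)$ for all $N$.*

*Proof.* Put $V(X)=\beta(\operatorname{ad}X)Y$. The formula for the differential of the exponential gives $d\pi(Y)\pi(\exp X)=\partial_V\pi(\exp X)$. Integrating by parts, we obtain $Y_\xi T_\xi(\psi)=T_\xi(\psi')$ with
$$\psi'=i\operatorname{div}(\psi V)+\xi(V-Y)\psi. \tag{4}$$
Moreover $\xi(V-Y)=\xi([X,\beta_1(\operatorname{ad}X)Y])$, where $\beta_1=(\beta-1)/z$. By (1) and (3), this function and all its differentials are $O((1+|X|_\xi)^2)$. The second assertion follows by taking adjoints. •

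### II.2. Two orthogonality estimates

**Lemma II.2.1.** *We have*
$$|\langle v,w\rangle|\le C_N(1+|\eta-\xi|_\xi^*)^{-N/3}\,\|v\|_{\xi,N}\|w\|_{\eta,N}.$$

*Proof.* Choose $Y$ maximizing $\delta=(\eta-\xi)(Y)$ subject to $|Y|_\xi\le1$ and $|Y|_\eta\le1$. Then $\delta=Y_\xi-Y_\eta$. The binomial formula gives
$$\delta^N|\langle v,w\rangle|\le\sum_k\binom Nk|\langle Y_\xi^kv,Y_\eta^{N-k}w\rangle|\le2^N\|v\|_{\xi,N}\|w\|_{\eta,N}.$$
Apply Lemma I.2.1, 2). •

**Lemma II.2.2.** *For $|X|\le2$,*
$$|\langle\pi(\exp X)v,v\rangle|\le C_N(1+|X|_\xi)^{-N}\|v\|_{\xi,N}^2.$$

*Proof.* We may assume $|X|_\xi\ge3$. Let $Y_0=A_\xi^{-1}B_\xi X$. Then $|Y_0|\le2$ and $|Y_0|_\xi\le|X|_\xi$. By (2), the number $a=\xi([X,Y_0])$ is at least $|X|_\xi^2-4$.

Put $Y=\beta(\operatorname{ad}X)Y_0$ and $Y'=e^{\operatorname{ad}X}Y=Y+[X,Y_0]$. Both have $\xi$-norm at most $C|X|_\xi$, by (3) and Lemma I.1.1. The operator $U=\pi(\exp X)$ satisfies $\widehat{Y'}U=U\widehat Y$, that is,
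$$aU=UY_\xi-Y'_\xi U.$$
Iterating $N$ times gives $a^N|\langle Uv,v\rangle|\le(C|X|_\xi)^N\|v\|_{\xi,N}^2$. •

### II.3. The decomposition

Choose a maximal family $(\xi_k)$ such that the balls $\{\eta:|\eta-\xi_k|_{\xi_k}^*<1\}$ are disjoint. By Lemma I.2.1, their dilates by some constant $C_0$ cover $\mathfrak g^*$. The same lemma and a comparison of volumes give, for every $\xi$,
$$\#\{k:|\xi_k-\xi|_\xi^*\le M\}\le C(1+M)^{2n}. \tag{5}$$
In particular the dilates by $2C_0$ have bounded overlap. Dividing bump functions by their sum, we get a partition of unity $(a_k)$ subordinate to these dilates, with $|d^la_k|\le C_l$ relative to $|\cdot|^*_{\xi_k}$.

Fix a radial window $\chi$ equal to $1$ near $0$, and put
$$T_k=(2\pi)^{-\dim\mathfrak g}\iint a_k(\eta)e^{-i\eta(X)}\chi(X)\pi(\exp X)\,dX\,d\eta.$$
Call a family of windows $(\psi_k)$ *bounded* if $\sup_kp_{\xi_k,N}(\psi_k)<\infty$ for each $N$. Then $T_k=T_{\xi_k}(\psi_k)$ for a bounded family, with bounds depending only on $n$ and $N$. Indeed, $\psi_k$ is the product of $\chi$ with the Fourier transform of $a_k(\xi_k+\cdot)$, and $|d^l\chi|_\xi\le C_l$ by (1).

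**Proposition II.3.1.**

1. *For any bounded family of windows, $\sum_k\|T_{\xi_k}(\psi_k)w\|^2\le C\|w\|^2$, where $C$ also depends on finitely many of the bounds.*
2. *The vectors $w_k=T_kw$ satisfy*
$$\sum_k\|w_k\|_{\xi_k,N}^2\le C_N\|w\|^2,\qquad\|w\|^2\le C\sum_k\|w_k\|^2.$$

*Proof.* Let $D_{kl}=1+\max(|\xi_k-\xi_l|_{\xi_k}^*,|\xi_k-\xi_l|_{\xi_l}^*)$. By (5) and Schur's test, the matrix $(D_{kl}^{-2n-1})$ is bounded on $\ell^2$. Lemmas II.1.1 and II.2.1 give
$$\|T_{\xi_k}(\psi_k)T_{\xi_l}(\psi_l)^*\|\le CD_{kl}^{-2n-1}.$$
This proves 1). The first inequality of 2) follows from 1) and Lemma II.1.1.

Fourier inversion, applied to the test function $\chi(X)\pi(\exp X)w$, gives $w=\sum w_k$ with absolute convergence. Put $m_k=\|w_k\|_{\xi_k,12n+6}$. The geometric mean of Lemma II.2.1 and the Cauchy–Schwarz inequality is
$$|\langle w_k,w_l\rangle|\le CD_{kl}^{-2n-1}(m_k\|w_k\|)^{1/2}(m_l\|w_l\|)^{1/2}.$$
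Summing over $k$ and $l$, we obtain
$$\|w\|^2\le C\sum m_k\|w_k\|\le C\|w\|\Big(\sum\|w_k\|^2\Big)^{1/2}.\qquad\bullet$$

## III. The coarse spectrum of a unitary representation

In this part $N=2n+5$.

### III.1. Lifting approximate eigenvalues

**Proposition III.1.1.** *There is a constant $R_0\geq1$, depending only on $n$, with the following property. Let $F$ be a Euclidean space of dimension at most $n$, let $\Phi:F\to\mathfrak g$ be linear, and let $\eta\in F^*$. Suppose that a unit vector $w$ satisfies*
$$\|(\widehat{\Phi Y}-\eta(Y))w\|\le|Y|_F\qquad(Y\in F).$$
*Then there are $\xi\in\mathfrak g^*$ and a unit vector $v$ such that $\|v\|_{\xi,N}\le R_0$ and $|\Phi^*\xi-\eta|_F^*\le C$.*

*Proof.* Choose $Y_k$ maximizing $\delta_k=(\Phi^*\xi_k-\eta)(Y_k)$ subject to $|Y_k|_F\le1$ and $|\Phi Y_k|_{\xi_k}\le1$. Then
$$\delta_kw_k=T_k(\widehat{\Phi Y_k}-\eta(Y_k))w-T_k(\Phi Y_k)_{\xi_k}w.$$
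Let $(e_j)$ be an orthonormal basis of $F$, and put $u_j=(\widehat{\Phi e_j}-\eta(e_j))w$. The squared norm of the first term is at most $\sum_j\|T_ku_j\|^2$. The operators in the second term come from a bounded family of windows, by Lemma II.1.1. Proposition II.3.1 therefore gives
$$\sum_k\big(\delta_k^2\|w_k\|^2+\|w_k\|_{\xi_k,N}^2\big)\le C\le C'\sum_k\|w_k\|^2.$$
So for some $k$ we have $w_k\ne0$, $\delta_k\le C$ and $\|w_k\|_{\xi_k,N}\le C\|w_k\|$.

By (0.5), $\eta-\Phi^*\xi_k=\eta_1+\Phi^*\zeta$ with $|\eta_1|_F^*\le C$ and $|\zeta|_{\xi_k}^*\le C$. Take $\xi=\xi_k+\zeta$ and $v=w_k/\|w_k\|$. Since $X_\xi=X_{\xi_k}-\zeta(X)$, Lemma I.2.1 gives $\|v\|_{\xi,N}\le C\|v\|_{\xi_k,N}$. •

### III.2. Descent to a subalgebra

The next result replaces the independence of polarization in Kirillov's theory.

**Proposition III.2.1.** *For each $R\ge1$ there is $\varepsilon(R,n)>0$ such that the following holds when $\varepsilon\le\varepsilon(R,n)$. Let $v$ be a unit vector with $\|v\|_{\xi,N}\le R$. Let $\mathfrak q$ be a Lie algebra of dimension $m\le n$ with a Euclidean norm, and let $\Phi:\mathfrak q\to\mathfrak g$ be a homomorphism. Assume*
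$$|[Y,Y']|\le|Y||Y'|,\qquad|\Phi Y|\le|Y|,\qquad|\xi(\Phi[Y,Y'])|\le|Y||Y'|.$$
*Then there is a unit vector $w$ such that $\|(\Phi Y)_\xi w\|\le C_R|Y|$ for all $Y\in\mathfrak q$.*

*Proof.* We average a suitable translate of $v$ over a small ball of $\mathfrak q$. Constants may depend on $R$. Let $M$ be large, and assume that $\varepsilon M^2$ is small.

*Step 1: the coefficients of translates.* For $|Z|_\xi\le M$ put
$$v_Z=\pi(\exp Z)v,\qquad c_Z(X)=e^{-i\xi(X)}\langle\pi(\exp X)v_Z,v_Z\rangle.$$
We have $|c_0(X)-1|\le\|X_\xi v\|\le R|X|_\xi$.

The derivative of $e^{-i\xi(X)}\pi(\exp X)$ in the direction $W$ is this operator multiplied on the right by $i(W'_\xi+\xi(W'-W))$, where $W'=\frac{1-e^{-\operatorname{ad}X}}{\operatorname{ad}X}W$. Thus (1) and (3) give $|dc_0(X)|_\xi\le C(1+|X|_\xi)^2$ for $|X|\le2$.

Let $|X|\le1$ and $X'=e^{-\operatorname{ad}Z}X$. Then $c_Z(X)=e^{i\xi(X'-X)}c_0(X')$ and $|X'|\le2$. By Lemma I.1.1 and (1),
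$$|X'-X|_\xi\le C\varepsilon M|X|_\xi,\qquad\xi(X'-X)=-\xi([Z,X])+O(\varepsilon M^2|X|_\xi).$$
Lemma II.2.2 now gives
$$|c_Z(X)|\le C(1+|X|_\xi)^{-N}. \tag{6}$$
The difference $c_Z(X)-e^{-i\xi([Z,X])}c_0(X)$ satisfies the bound (6), and it is also $O(\varepsilon M^2(1+|X|_\xi)^3)$. The geometric mean of these two bounds is
$$|c_Z(X)-e^{-i\xi([Z,X])}c_0(X)|\le C\varepsilon^{1/2}M(1+|X|_\xi)^{-n-1}. \tag{7}$$

*Step 2: an upper bound for averages.* Let $I$ be the volume of the unit ball of the norm $\nu(Y)=\max(|Y|,|\Phi Y|_\xi)$ on $\mathfrak q$. By homogeneity,
$$\int(1+\nu(Y))^{-n-1}dY\le CI.$$
For $\psi$ supported in $\{|Y|\le1/M\}$ put
$$S(\psi)=\int_{\mathfrak q}\psi(Y)e^{-i\xi(\Phi Y)}\pi(\exp\Phi Y)\,dY.$$
Write $*$ for the Campbell–Hausdorff product of $\mathfrak q$. A change of variables gives
$$\|S(\psi)v_Z\|^2=\int\psi^\sharp(Y)c_Z(\Phi Y)\,dY,\qquad\psi^\sharp(Y)=\int\overline{\psi(Y')}\,\psi(Y'*Y)\,e^{i\theta}J\,dY'.$$
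Here $J=1+O(1/M)$ is a Jacobian, and $\theta=\xi(\Phi(Y'+Y-Y'*Y))$. The hypotheses on $\mathfrak q$ give $\theta=O(M^{-2})$. The function $\psi^\sharp$ is supported in $\{|Y|\le3/M\}$. By (6),
$$\|S(\psi)v_Z\|^2\le CI\sup|\psi|^2. \tag{8}$$

*Step 3: a lower bound.* Take $\psi(Y)=M^{m/2}\psi_0(MY)$, where $\psi_0\ge0$ is a fixed radial bump function equal to $1$ near $0$. Then $|\psi^\sharp|\le C$ and $\operatorname{Re}\psi^\sharp\ge0$ everywhere, and $\operatorname{Re}\psi^\sharp\ge c$ for $|Y|\le c/M$.

Let $\rho$ be a fixed smooth probability density, radial for $|\cdot|_\xi$ and supported in the ball of radius $\frac12$. Let $Z/M$ be distributed according to the convolution square of $\rho$. The mean $\omega(X)$ of $e^{-i\xi([Z,X])}$ is then a fixed nonnegative Schwartz function of $M|B_\xi X|_\xi^*$, equal to $1$ at the origin. By (2):

- $\omega(\Phi Y)\ge\frac12$ when $\nu(Y)\le c/M$;
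- $\omega(\Phi Y)\le C(1+M\nu(Y))^{-n-2}$ on the support of $\psi^\sharp$.

By (7), the mean of $\|S(\psi)v_Z\|^2$ is at least
$$\int\big(\operatorname{Re}\psi^\sharp(Y)-R|\Phi Y|_\xi\,|\psi^\sharp(Y)|\big)\,\omega(\Phi Y)\,dY-C\varepsilon^{1/2}MI.$$
By the two bounds on $\omega$, this is at least
$$\big(cM^{-m}-CM^{-m-1}-C\varepsilon^{1/2}M\big)I.$$
Fix first $M$ and then $\varepsilon(R,n)$ so that the bracket is at least $\frac c2M^{-m}$. For some $Z$, the vector $w=S(\psi)v_Z$ then satisfies $\|w\|^2\ge c_RI$.

Formula (4), applied in $\mathfrak q$, gives $(\Phi Y)_\xi w=S(\psi')v_Z$ with $\sup|\psi'|\le C_R|Y|$. By (8), its norm is at most $C_R|Y|\,\|w\|$. •

### III.3. Restrictions and tensor products

From now on we require $\varepsilon\le\varepsilon(2^NR_0,n)$, and we put $r_0=3R_0$ and $\Sigma(\pi)=\{d_\pi<r_0\}$. The point furnished by Proposition III.1.1 lies in $\Sigma(\pi)$. So do its translates under $G_1$, by Lemma I.3.1.

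**Theorem III.3.1.**

1. *Up to $\approx$, the set $\Sigma(\pi)$ is unchanged if one changes the norm or increases $r_0$. For $G=\mathbb R^m$ it is the $r_0$-neighbourhood of the support of the spectral measure.*
2. *For every homomorphism $\varphi:H\to G$, we have $\Sigma(\pi\circ\varphi)\approx\varphi^*\Sigma(\pi)$. If $\|d\varphi\|\le1$, the distance is bounded in terms of $n$ alone.*
3. *We have $\Sigma(\pi_1\otimes\pi_2)\approx\Sigma(\pi_1)+\Sigma(\pi_2)$.*
4. *If $\pi$ is weakly equivalent to a family $(\pi_s)$, then $\Sigma(\pi)=\bigcup_s\Sigma(\pi_s)$.*

*Proof.* Suppose $d_\pi(\eta)<r$. Apply Proposition III.1.1 to $F=(\mathfrak g,r|\cdot|_\eta)$, and move the resulting point and vector by Lemmas I.3.2 and I.3.1. We obtain $\xi$ and a unit vector $v$ such that
$$|\xi-\eta|\le C_r,\qquad\xi\in\Sigma(\pi),\qquad\|v\|_{\xi,N}\le2^NR_0. \tag{9}$$
In particular $\{d_\pi<r\}\approx\Sigma(\pi)$ for each $r\ge r_0$.

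We next prove 2) when $\|d\varphi\|\le1$. Let $\eta\in\Sigma(\pi\circ\varphi)$. By (0.3), the infimum defining $d_{\pi\circ\varphi}(\eta)$ may be taken over vectors which are smooth for $G$. Proposition III.1.1, with $F=(\mathfrak h,r_0|\cdot|_\eta)$, gives $\xi$ such that $|\varphi^*\xi-\eta|_\eta^*\le C$. Lemma I.3.2 gives $h\in H_1$ such that
$$|\varphi^*(\varphi(h)\xi)-\eta|\le C.$$
Since $\varphi(h)\in G_1$, we have $\varphi(h)\xi\in\Sigma(\pi)$.

Conversely, every point of $\Sigma(\pi)$ is within $C$ of a point $\xi$ as in (9). By (1) and Lemma I.1.1, Proposition III.2.1 applies to $\mathfrak q=(\mathfrak h,|\cdot|_{\varphi^*\xi})$. It gives $d_{\pi\circ\varphi}(\varphi^*\xi)\le C$. By (9) for $H$, the point $\varphi^*\xi$ is within $C$ of $\Sigma(\pi\circ\varphi)$.

Any two permitted norms are dominated by a third. Applying the preceding result to the identity map proves independence of the norm, and hence 2) in general. For $G=\mathbb R^m$ we have $|\cdot|_\xi=|\cdot|$, and $d_\pi$ is the distance to the support of the spectral measure.

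For 3), give $\mathfrak g\oplus\mathfrak g$ the orthogonal sum norm. Then
$$d_{\pi_1\boxtimes\pi_2}(\xi_1,\xi_2)^2=d_{\pi_1}(\xi_1)^2+d_{\pi_2}(\xi_2)^2.$$
So $\Sigma(\pi_1\boxtimes\pi_2)\approx\Sigma(\pi_1)\times\Sigma(\pi_2)$. Apply 2) to the diagonal embedding.

For 4), let $L=-\sum_j(X_j-i\xi(X_j))^2$, an element of the enveloping algebra. By (0.3), $d_\pi(\xi)\ge r_0$ if and only if $\pi(f^**(L-r_0^2)f)\ge0$ for all $f\in C_c^\infty(G)$. This condition depends only on the kernel of $\pi$ in $C^*(G)$. It holds for a direct sum if and only if it holds for every summand. •

### III.4. The wave front set

**Theorem III.4.1.** *We have $WF(\pi)=AC(\Sigma(\pi))$.*

*Proof.* Write $u_\psi(\xi)$ for the operator in (0.4).

Suppose $\xi_0\notin AC(\Sigma(\pi))$. Apply Proposition III.1.1 to multiples of the Euclidean norm. It shows that, for large $\eta$ in a conic neighbourhood $\Gamma$ of $\xi_0$,
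$$\|w\|\le C|\eta|^{-1}\max_{|Y|\le1}\|Y_\eta w\|\qquad\text{for all }w. \tag{10}$$
Take $\psi$ with small support and $\xi$ in a smaller cone. Then $\eta_X=\xi\circ\beta(\operatorname{ad}X)$ lies in $\Gamma$, and has norm at least $|\xi|/2$, for all $X\in\operatorname{supp}\psi$.

Cut $\psi$ into $O(|\xi|^{n/2})$ pieces $\psi_1$. Each is supported in a ball of radius $|\xi|^{-1/2}$ about a point $X_0\in\operatorname{supp}\psi$, and has $l$-th derivatives $O(|\xi|^{l/2})$. As in (4), applying $Y_{\eta_{X_0}}$ to $u_{\psi_1}(\xi)$ replaces $\psi_1$ by
$$i\operatorname{div}(\psi_1V)+(\eta_X-\eta_{X_0})(Y)\,\psi_1.$$
This is $|\xi|^{1/2}$ times a function of the same kind. Each use of (10) therefore gains a factor $|\xi|^{-1/2}$. Hence $u_\psi(\xi)$ decreases rapidly, and $\xi_0\notin WF(\pi)$.

Conversely, let $\xi\in\Sigma(\pi)$ tend to infinity in the direction of $\xi_0$. By (1) there are unit vectors $v$ such that
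$$c(X):=e^{-i\xi(X)}\langle\pi(\exp X)v,v\rangle=1+O(|\xi|^{1/2}|X|).$$
Fix $\delta>0$ and put $t=\delta|\xi|$. Let $b$ be a Schwartz function of integral $1$ whose Fourier transform is supported in the unit ball. Then
$$\int t^{\dim\mathfrak g}\,b(tX)\psi(X)c(X)\,dX\longrightarrow\psi(0).$$
By Fourier inversion, this integral is at most $Ct^n\sup_{|\eta-\xi|\le t}\|u_\psi(\eta)\|$ in modulus. If $\psi(0)\ne0$, rapid decrease is therefore impossible in any conic neighbourhood of $\xi_0$. •

## IV. Comparison with coadjoint orbits

### IV.1. Induced and square-integrable representations

In the next two lemmas, $H$ is a closed subgroup and $\pi=\operatorname{Ind}_H^G\tau$. We write $\tau^g$ for the conjugate representation of $gHg^{-1}$.

**Lemma IV.1.1.** *If $\xi\in\Sigma(\pi)$, there are $g\in G$ and a unit vector $w$ of $\tau^g$ such that $\|Y_\xi w\|\le r_0|Y|_\xi$ for all $Y\in g\mathfrak h$.*

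*Proof.* Realize $\pi$ on half-densities on $G/H$ with values in the bundle associated with $\tau$. There are a smooth vector $v$ and a point $x=gH$ such that
$$\sum_j\|((X_j)_\xi v)(x)\|^2<r_0^2\|v(x)\|^2.$$
For $Y\in g\mathfrak h$ we have $(Y_\xi v)(x)=(Y_\xi+ia)v(x)$, where the real number $a$ comes from the half-densities. Since $Y_\xi$ is symmetric on the fibre, the norm of this vector is at least $\|Y_\xi v(x)\|$. Take $w=v(x)/\|v(x)\|$. •

**Lemma IV.1.2.** *Let $0<\delta\le1$, and suppose that $|X|\le\delta$ and $\exp X\in H$ imply $X\in\mathfrak h$. If a unit vector $w$ of $\tau$ satisfies $\|Y_\xi w\|\le r|Y|_\xi$ for all $Y\in\mathfrak h$, then $d_\pi(\xi)\le C_{r,\delta}$.*

*Proof.* We use the norm $|\cdot|_\xi$ throughout. By Lemma I.1.1, the bracket has norm at most $\frac14$ for it. Let $\mathfrak s$ be the orthogonal complement of $\mathfrak h$.

The map $X\mapsto\exp(X)H$ is injective on the ball of radius $c\delta$ in $\mathfrak s$. Indeed, if $X$ and $X'$ have the same image, then $(-X)*X'\in\mathfrak h$. This element equals $X'-X+O(c\delta|X'-X|_\xi)$, which forces $X=X'$.

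For $X$ in this ball and $|Z|_\xi\le1$, the equation
$$e^{-\operatorname{ad}X}Z=\frac{1-e^{-\operatorname{ad}X}}{\operatorname{ad}X}V+W,\qquad V\in\mathfrak s,\quad W\in\mathfrak h,$$
has a unique solution, and $V$, $dV$ and $W$ are bounded. The difference $V+W-Z$ is the bracket of $X$ with a bounded element. So $\xi(V+W-Z)$ is bounded, by (1).

In this chart, $\widehat Z=i(\partial_V+\frac12\operatorname{div}V)+\widehat W$. Take $v(X)=\psi(X)e^{-i\xi(X)}w$, where $\psi$ is a fixed bump function on the ball. Then
$$e^{i\xi(X)}Z_\xi v=i(\partial_V\psi+\tfrac12\psi\operatorname{div}V)\,w+\psi\,\big(\xi(V+W-Z)+W_\xi\big)w.$$
The $L^2$ norm of the right side is at most $C_{r,\delta}\|v\|$. •

**Lemma IV.1.3.** *Let $\tau$ be a representation of a Lie group, and let $(g_z)$ be a measurable family of group elements such that*
$$\int|\langle w,\tau(g_z)u\rangle|^2dz=\|w\|^2\|u\|^2\qquad\text{for all }u,w.$$
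*Given unit vectors $e,w$ and linear forms $\lambda,\eta$, there exists $z$ such that, for all $Y$,*
$$|(g_z\lambda-\eta)(Y)|\le\sqrt{2n}\,\big(\|Y_\eta w\|+\|(g_z^{-1}Y)_\lambda e\|\big).$$

*Proof.* Let $(u_j)$ and $(e_j)$ be bases of the real vector spaces $\{Y_\eta w\}$ and $\{Y_\lambda e\}$, orthonormal for the real part of the scalar product. By integration in $z$, there is $g=g_z$ such that $\langle w,\tau(g)e\rangle\ne0$ and
$$\sum_j|\langle u_j,\tau(g)e\rangle|^2+\sum_j|\langle w,\tau(g)e_j\rangle|^2\le2n\,|\langle w,\tau(g)e\rangle|^2.$$
Apply the Cauchy–Schwarz inequality to the identity
$$(g\lambda-\eta)(Y)\langle w,\tau(g)e\rangle=\langle Y_\eta w,\tau(g)e\rangle-\langle w,\tau(g)(g^{-1}Y)_\lambda e\rangle.\qquad\bullet$$

*Remark:* Let $G$ be compact and connected, with an invariant norm. A unit highest weight vector $e$ of $\pi_\lambda$ satisfies $\|Y_\lambda e\|\le|Y|_\lambda$, by the usual $\mathfrak{sl}_2$ computation. Lemmas IV.1.3, I.2.1 and I.3.2 then give $\Sigma(\pi_\lambda)\approx G\lambda$.

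### IV.2. Solvable groups

Let $G$ be connected, simply connected and solvable. Let $f\in\mathfrak g^*$, and let $G'_f$ be Pukanszky's reduced stabilizer, an open subgroup of the stabilizer of $f$. To each character $\chi$ of $G'_f$ with differential $if$ is attached a representation $\pi_{f,\chi}$ ([AK], [Pu1]). If $G$ is of type I, these are exactly its irreducible representations. In general, every primitive ideal of $C^*(G)$ is the kernel of a direct integral of such representations [Pu2].

Any unitary representation $\pi$ is therefore weakly equivalent to the family of those $\pi_{f,\chi}$ which it weakly contains. The set $\Omega(\pi)$ is the union of the corresponding orbits $Gf$.

We recall the construction ([AK, Ch. I and II], [B]). Let $\mathfrak n$ be the nilradical. One may take as polarization the sum of an invariant positive polarization of $\mathfrak n$ at $f|_{\mathfrak n}$ and a real polarization of the stabilizer of $f|_{\mathfrak n}$. Let $\mathfrak d\subset\mathfrak e$ be the two associated real subalgebras. The following facts are standard.

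(a) The subalgebra $\mathfrak d$ is the orthogonal of $\mathfrak e$ in $\mathfrak g$ for $f([\cdot,\cdot])$. Pukanszky's condition $f+\mathfrak e^\perp\subset Gf$ holds.

(b) The group $E=G'_fE^0$, with Lie algebra $\mathfrak e$, is closed, and $\pi_{f,\chi}=\operatorname{Ind}_E^G\tau$ for the representation $\tau$ in (d).

(c) The space $\mathcal V=(\mathfrak e\cap\mathfrak n)/(\mathfrak d\cap\mathfrak n)$ is an abelian quotient of two ideals of $\mathfrak e$, and it is symplectic. It acts simply transitively on the orbit $O=E\cdot f|_{\mathfrak e}$. Through the resulting bijection $\mu:\mathcal V\to O$, with $\mu(0)=f|_{\mathfrak e}$, the group $E$ acts affinely on $\mathcal V$, with linear part $\operatorname{Ad}$. Thus $p_Y(z)=\mu(z)(Y)$ is a polynomial of degree at most $2$. Modulo constants, every linear form on $\mathcal V$ is some $p_Y$.

(d) The representation $\tau$ acts on the Fock space of $\mathcal V$, and $\widehat Y$ is the Wick quantization of $p_Y$. It differs from the Weyl quantization by a scalar of modulus at most $C|Y|$, since this scalar is a combination of eigenvalues of $\operatorname{ad}Y$.

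Conjugating these data by $g\in G$ gives data of the same kind at $gf$, and an equivalent representation.

**Theorem IV.2.1.** *For every unitary representation $\pi$ of $G$, we have $\Sigma(\pi)\approx\Omega(\pi)$. Consequently $WF(\pi)=AC(\Omega(\pi))$, and $WF(\pi\circ\varphi)=AC(\varphi^*\Omega(\pi))$ for every homomorphism $\varphi:H\to G$.*

*Proof.* By Theorems III.3.1 and III.4.1, it suffices to prove $\Sigma(\pi_{f,\chi})\approx Gf$ with a constant depending only on $n$. Write $\pi=\pi_{f,\chi}$.

*Step 1: a Hermitian norm on $\mathcal V$.* Give $\mathcal V$ the quotient norm, and write its symplectic form as $\langle\Lambda x,y\rangle$. The operator $S=\operatorname{ad}Y$ on $\mathcal V$ has norm at most $|Y|$, and $\Lambda S=-S^t\Lambda$. By Heinz's inequality, $S$ also has norm at most $|Y|$ for the norm $x\mapsto\big||\Lambda|^{1/2}x\big|$.

This last norm is Hermitian, with the symplectic form as imaginary part. We use it from now on. The Hessian of $p_Y$ is then bounded by $|Y|$. Let $e$ be the normalized Gaussian vector associated with this norm.

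*Step 2: the coarse spectrum is close to the orbit.* Let $\xi\in\Sigma(\pi)$. After conjugating the data, Lemma IV.1.1 gives a unit vector $w$ of $\tau$ with $\|Y_\xi w\|\le r_0|Y|_\xi$ on $\mathfrak e$.

The translations by $z\in\mathcal V$ satisfy the orthogonality relations of the Heisenberg group. Apply Lemma IV.1.3 with $\lambda=\mu(0)$. For some $z$ we obtain
$$|p_Y(z)-\xi(Y)|\le C\big(|Y|_\xi+|dp_Y(z)|\big)\qquad(Y\in\mathfrak e).$$
By (0.5), there is $u\in\mathcal V$ with $|u|\le C$ such that
$$\xi(Y)=p_Y(z)+dp_Y(z)u+O(|Y|_\xi).$$
The bound on the Hessian gives $\xi(Y)=p_Y(z+u)+O(|Y|_\xi)$. Hence $\mu(z+u)$ has an extension $\eta\in\mathfrak g^*$ with $|\eta-\xi|_\xi^*\le C$. By (a), $\eta\in Gf$. Lemma I.3.2 shows that $\xi$ is within $C$ of $Gf$.

*Step 3: a localized vector for $\tau$.* Let $\mathfrak j$ be the Poisson algebra of real polynomials $p=p_2+p_1+p_0$ of degree at most $2$ on $\mathcal V$. Weyl quantization integrates to a unitary representation of the corresponding simply connected group. The dimension of $\mathfrak j$ is bounded in terms of $n$, and in this step we enlarge $n$ accordingly. For $L\ge1$ and $\delta>0$ put
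$$|p|^2=L^2|p_2|^2+\delta^2|p_1|^2+\delta^4L^{-2}|p_0|^2.$$
The bracket of $\mathfrak j$ has norm at most $C/L$.

Let $\zeta\in\mathfrak j^*$ be evaluation at $0$. The form $\zeta([\cdot,\cdot])$ involves only the linear terms, on which $B_\zeta^2=-\delta^{-4}$. So $|p|_\zeta^2\ge|p_2|^2+|p_1|^2$. The operator $p_\zeta$ is the Weyl quantization of $p_2+p_1$. Consequently $\|e\|_{\zeta,N}\le R$, with $R$ independent of $L$ and $\delta$.

Fix $L$ so large that Proposition III.2.1 applies with this $R$. Then choose $\delta$ so small that $|p_Y|\le CL|Y|$ for all $Y\in\mathfrak e$. Apply that proposition to $\mathfrak q=(\mathfrak e,CL|\cdot|_f)$ and $\Phi Y=p_Y$. In view of (d), we obtain a unit vector $w$ of $\tau$ with
$$\|Y_fw\|\le C|Y|_f\qquad(Y\in\mathfrak e).$$

*Step 4: the orbit is close to the coarse spectrum.* We check the hypothesis of Lemma IV.1.2 with $\delta=1$. Suppose $|X|\le1$ and $\exp X\in E$.

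By (c), the orbit $O$ is the graph of a polynomial map of degree at most $2$. So it is the zero set of the space $\mathcal I$ of polynomials of degree at most $2$ on $\mathfrak e^*$ which vanish on it. The element $\exp X$ preserves $\mathfrak e$ and $\mathcal I$. Taking the logarithmic series, we see that $X$ preserves them too.

Thus $\operatorname{ad}^*(X)f|_{\mathfrak e}$ is tangent to $O$, and $f([X-Y,\mathfrak e])=0$ for some $Y\in\mathfrak e$. By (a), $X\in\mathfrak e$.

Step 3 and Lemma IV.1.2 now give $d_\pi(f)\le C$. By conjugation of the data, $d_\pi\le C$ on all of $Gf$. We conclude by (9). •

### IV.3. Tempered representations

In this section the groups are linear and reductive, and the norms are multiples of those defined by a Cartan involution. Constants may depend on the groups and on the representations. We first show that the coarse spectrum is insensitive to translation functors.

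**Lemma IV.3.2.** *Let $\sigma,\sigma'$ be irreducible unitary representations of a connected reductive group, and let $F$ be a finite-dimensional representation. Suppose the Harish-Chandra module of $\sigma$ embeds in that of $\sigma'\otimes F$. Then $d_{\sigma'}\le C(1+d_\sigma)$.*

*Proof.* Let $K$ be the maximal compact subgroup, and give $F$ a $K$-invariant scalar product. On the $K$-finite vectors of $\sigma$, the norm induced by $\sigma'\otimes F$ has the form $\|e^Dv\|$. Here $D$ is symmetric and preserves the finite-dimensional isotypic spaces.

The failure of $\widehat X$ to be symmetric for this second norm comes from $F$ alone. Hence
$$R=e^D\widehat Xe^{-D}-e^{-D}\widehat Xe^D\qquad\text{satisfies}\qquad\|R\|\le C|X|.$$
Between the eigenspaces of $D$, this reads $R_{ab}=2\sinh(a-b)\widehat X_{ab}$.

Choose $\psi\in C_c^\infty(-1,1)$ with $\int|\psi|^2=1$. For a $K$-finite unit vector $v$ put $v_t=e^{-D}\psi(D-t)v$. Then $\int\|e^Dv_t\|^2dt=1$. With $h(u)=(1+e^{-u})^{-1}$, we have
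$$e^DX_\xi v_t-\psi(D-t)X_\xi v=\sum_{a\ne b}\Big(h(a-b)\psi(b-t)+\frac{\psi(b-t)-\psi(a-t)}{2\sinh(a-b)}\Big)R_{ab}v_b.$$
We claim that both parts of this finite sum have norm at most $C\|R\|$ in $L^2(dt)$. Note that $R_{aa}=0$.

The function $h$ is holomorphic and bounded on $|\operatorname{Im}u|\le2$. For $|b-t|\le1$ it therefore has an expansion
$$h(a-b)=\sum_kh_k(a-t)(b-t)^k,\qquad\sup|h_k|\le C2^{-k}.$$
So the first part has norm at most $C\|R\|\,\|\psi(D-t)v\|$ for each $t$.

The Fourier transform in $t$ of the second part is $\hat\psi(s)\sum k_s(a-b)R_{ab}e^{isb}v_b$, where
$$k_s(u)=\frac{1-e^{isu}}{2\sinh u}=-\frac{iu}{2\sinh u}\int_0^se^{iyu}\,dy.$$
This function is the Fourier transform of a measure of mass at most $C|s|$. The operator with blocks $k_s(a-b)R_{ab}$ is the integral of $e^{iyD}Re^{-iyD}$ against that measure, so its norm is at most $C|s|\,\|R\|$. Plancherel's formula proves the claim.

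Since $|X_j|\le|X_j|_\xi=1$, we obtain
$$\int\sum_j\|e^D(X_j)_\xi v_t\|^2dt\le2\sum_j\|(X_j)_\xi v\|^2+C.$$
The $K$-finite vectors are dense in the smooth topology. So the quotient in $(**)$, computed in $\sigma'\otimes F$, is at most $C(1+d_\sigma(\xi))^2$ for some vector $v_t$. Discarding the action on $F$ changes each $(X_j)_\xi$ by an operator of norm at most $C$, and leaves a multiple of $\sigma'$. •

**Lemma IV.3.3.** *Let $\sigma$ be a discrete series, or a nonzero limit of discrete series, of a connected reductive group $M$ with compact centre. Then $\Sigma(\sigma)$ is contained in the sum of $WF(\sigma)$ and a ball.*

*Proof.* Let $\mathfrak t$ be a compact Cartan subalgebra, and let $\mathcal C\subset\mathfrak t^*$ be the open Weyl chamber defining $\sigma$. By the translation principle [Kn, § XII.7], the Harish-Chandra module of $\sigma$ is a direct summand of that of $\sigma'\otimes F$, for a discrete series $\sigma'$. The parameter $\lambda$ of $\sigma'$ may be taken arbitrarily far along a half-line with direction in $\mathcal C$. By adjunction, $\sigma'$ embeds in $\sigma\otimes F^*$.

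Lemma IV.3.2 and (9) show that $\Sigma(\sigma)$ and $\Sigma(\sigma')$ are at finite distance. In particular the wave front sets agree, and we may replace $\sigma$ by $\sigma'$. By [R] (see also [HHO]), $WF(\sigma')=AC(M\lambda)$.

Let $e$ be a unit highest weight vector of the lowest $K$-type of $\sigma'$. Its weight is $\lambda+O(1)$. The Casimir operators of $M$ and of $K$ both act on $e$ by $|\lambda|^2+O(|\lambda|)$. Therefore $\sum\|\widehat Xe\|^2=O(|\lambda|)$, where the sum runs over an orthonormal basis of $\mathfrak t^\perp$. It follows that
$$\|Y_\lambda e\|\le C_1|\lambda|^{1/2}|Y|,$$
with $C_1$ independent of $\lambda$. Fix $\lambda$ so large that the closed ball $Q$ of radius $\sqrt{2n}\,C_1|\lambda|^{1/2}$ about $\lambda$ lies in the open cone $M\mathcal C$.

Let $\eta\in\Sigma(\sigma')$. Schur's orthogonality relations allow us to apply Lemma IV.1.3. Together with (0.5), it gives $\eta'\in MQ$ with $|\eta'-\eta|_\eta^*\le C$. By Lemma I.3.2, $\eta$ is at bounded distance from $MQ$.

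It remains to compare $MQ$ with $AC(M\lambda)$. Let $p:M\mathcal C\to\mathcal C$ send $g\lambda'$ to $\lambda'$. Its differential at $g\lambda'$ is $\zeta\mapsto(g^{-1}\zeta)|_{\mathfrak t}$.

Given $u\in\mathfrak t^*$, consider the form $gu$ on $g\mathfrak t$, and extend it by zero on the orthogonal complement. This defines a smooth vector field on $M\mathcal C$ which projects to the constant field $u$. Its norm is at most $|u|$, because $|gY|\ge|Y|$ for $Y\in\mathfrak t$. The inverse image under $p$ of a compact subset of $\mathcal C$ is closed in $\mathfrak m^*$. Hence every segment in $\mathcal C$ lifts, from any initial point, to a path of no greater length.

For $\eta'\in MQ$ and $0<t\le1$, we deduce
$$\operatorname{dist}(\eta',tM\lambda)\le|p(\eta')-t\lambda|\le C.$$
Letting $t\to0$, we find a point of $AC(M\lambda)$ within $C$ of $\eta'$. •

**Theorem IV.3.1.** *Let $\pi,\pi'$ be irreducible tempered representations of a connected linear reductive group $G$. Then $\Sigma(\pi)$ is contained in the sum of $WF(\pi)$ and a ball. For every homomorphism $\varphi:H\to G$,*
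$$WF(\pi\circ\varphi)=\overline{\varphi^*WF(\pi)},\qquad WF(\pi\otimes\pi')=\overline{WF(\pi)+WF(\pi')}.$$

*Proof.* By the Knapp–Zuckerman classification [Kn, Ch. XIV], $\pi=\operatorname{Ind}_P^G\tau$, where $P=MAN$ is a parabolic subgroup and $\tau=\sigma\otimes e^{i\nu}\otimes1$. The restriction of $\sigma$ to $M^0$ is a finite sum of representations covered by Lemma IV.3.3. Let $\Phi:\mathfrak p\to\mathfrak m$ be the projection.

Let $\xi\in\Sigma(\pi)$. Since $G=KP$ and the norm is $K$-invariant, we may assume that $g=e$ in Lemma IV.1.1. Apply Proposition III.1.1 to $\sigma$, with $F=(\mathfrak p,r_0|\cdot|_\xi)$ and the form $\xi|_{\mathfrak p}-\nu$. Then apply Lemma IV.3.3. We obtain $\eta\in WF(\sigma)$ such that
$$|(\xi-\Phi^*\eta)(Y)|\le C|Y|_\xi\qquad(Y\in\mathfrak p).$$
So $\Phi^*\eta$ has an extension $\xi_0\in\mathfrak g^*$ with $|\xi_0-\xi|_\xi^*\le C$.

We have $\Phi^*\eta\in WF(\tau)$. By [HHO, Th. 1.1], every element of $\mathfrak g^*$ whose restriction lies in $WF(\tau)$ belongs to $WF(\operatorname{Ind}_P^G\tau)$. Hence $\xi_0\in WF(\pi)$. Since $WF(\pi)$ is $G$-invariant, Lemma I.3.2 proves the first assertion.

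By Theorems III.3.1 and III.4.1, $WF(\pi\circ\varphi)=AC(\varphi^*\Sigma(\pi))$. This closed cone contains $\varphi^*WF(\pi)$. By the first assertion, it is contained in $AC(\varphi^*WF(\pi))=\overline{\varphi^*WF(\pi)}$.

Finally, $\pi\boxtimes\pi'$ is an irreducible tempered representation of $G\times G$. Its wave front set is $AC(\Sigma(\pi)\times\Sigma(\pi'))$, which is contained in $WF(\pi)\times WF(\pi')$. To see that they are equal, recall that $WF(\pi)$ consists of nilpotent elements [Hw2]. For $\xi\in WF(\pi)$ the Jacobson–Morozov theorem therefore gives $t\xi\in G\xi$ for all $t>0$.

By [R] and [HHO], the wave front set of an irreducible tempered representation is the asymptotic cone of the finite union of orbits attached to it, and the set attached to $\pi\boxtimes\pi'$ is the product of those attached to $\pi$ and $\pi'$. These sets are semi-algebraic. By curve selection, each point of their asymptotic cones is a limit of points $t\,\xi(t)$, with $\xi(t)$ in the set, as $t\to0^+$ through all small values. So the asymptotic cone of the product is the product of the asymptotic cones. The formula for $\pi\otimes\pi'$ now follows by taking for $\varphi$ the diagonal embedding. •

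## References

[AK] L. Auslander, B. Kostant, *Polarization and unitary representations of solvable Lie groups*, Invent. Math. 14 (1971), 255–354.

[B] P. Bernat et al., *Représentations des groupes de Lie résolubles*, Dunod 1972.

[BC] J.-M. Bony, J.-Y. Chemin, *Espaces fonctionnels associés au calcul de Weyl-Hörmander*, Bull. Soc. Math. France 122 (1994), 77–118.

[BW] J. Budde, T. Weich, *Wave front sets of nilpotent Lie group representations*, J. Funct. Anal. 288 (2025).

[Gl] P. Głowacki, *The Melin calculus for general homogeneous groups*, Ark. Mat. 45 (2007), 31–48.

[He] G. Heckman, *Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups*, Invent. Math. 67 (1982), 333–356.

[HHO] B. Harris, H. He, G. Ólafsson, *Wave front sets of reductive Lie group representations*, Duke Math. J. 165 (2016), 793–846.

[Hr] L. Hörmander, *The Weyl calculus of pseudodifferential operators*, Comm. Pure Appl. Math. 32 (1979), 359–443.

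[HW] B. Harris, T. Weich, *Wave front sets of reductive Lie group representations III*, Adv. Math. 313 (2017), 176–236.

[Hw1] R. Howe, *Kirillov theory for compact p-adic groups*, Pacific J. Math. 73 (1977), 365–381.

[Hw2] R. Howe, *Wave front sets of representations of Lie groups*, in *Automorphic forms, representation theory and arithmetic*, Tata Institute, Bombay 1981.

[Ki] A. A. Kirillov, *Lectures on the orbit method*, Amer. Math. Soc. 2004.

[Kn] A. W. Knapp, *Representation theory of semisimple groups*, Princeton 1986.

[Ko] T. Kobayashi, *Discrete decomposability of the restriction of $A_{\mathfrak q}(\lambda)$ with respect to reductive subgroups II*, Ann. of Math. 147 (1998), 709–729.

[Kt] M. Kitagawa, *Criteria for discrete decomposability and admissibility in the branching problem*, arXiv:2609.06458.

[KV] M. Kashiwara, M. Vergne, *K-types and singular spectrum*, Lecture Notes in Math. 728 (1979), 177–200.

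[M1] D. Manchon, *Weyl symbolic calculus on any Lie group*, Acta Appl. Math. 30 (1993), 159–186.

[M2] D. Manchon, *Front d'onde et propagation des singularités pour un vecteur-distribution*, arXiv:math/9811010.

[N] P. D. Nelson, *Spectral aspect subconvex bounds for $U_{n+1}\times U_n$*, Invent. Math. 232 (2023), 1273–1438.

[NV] P. D. Nelson, A. Venkatesh, *The orbit method and analysis of automorphic forms*, Acta Math. 226 (2021), 1–209.

[Po] N. S. Poulsen, *On $C^\infty$-vectors and intertwining bilinear forms for representations of Lie groups*, J. Funct. Anal. 9 (1972), 87–120.

[Pu1] L. Pukanszky, *Unitary representations of solvable Lie groups*, Ann. Sci. École Norm. Sup. 4 (1971), 457–608.

[Pu2] L. Pukanszky, *The primitive ideal space of solvable Lie groups*, Invent. Math. 22 (1973), 75–118.

[R] W. Rossmann, *Picard–Lefschetz theory and characters of a semisimple Lie group*, Invent. Math. 121 (1995), 579–611.
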